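# Local uniformization for valuations of transcendence defect at most two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a function field of any dimension over a perfect field of characteristic $p>0$. We prove that every valuation of $K$ of transcendence defect at most two admits local uniformization, with no extension of $K$. In dimension four this leaves only the valuations of rational rank one with algebraic residue field.

## 1. Introduction

Let $K/k$ be a function field of transcendence degree $n$. Let $v$ be a valuation of $K$, trivial on $k$, with ring $\mathcal O_v$ and residue field $Kv$. We say that $v$ admits *local uniformization* if every finite subset of $\mathcal O_v$ lies in a regular local ring that is essentially of finite type over $k$, has fraction field $K$, and is dominated by $\mathcal O_v$. The standard measure of the complexity of $v$ is its *transcendence defect*
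$$\delta(v)=n-\operatorname{rat.rk}v-\operatorname{trdeg}(Kv/k)\ge0 .$$

Novacoski and Spivakovsky [NS2] computed the Kähler differentials of pure extensions of valuation rings by exhausting the larger ring by simple subalgebras. Maex [Ma] has since studied the cotangent complex of general extensions using key polynomials. The main open problem behind such descriptions is whether a valuation ring can be exhausted by *regular* subalgebras. This is local uniformization.

**Previous results.** Zariski [Za] proved local uniformization in characteristic zero. In characteristic $p$ it is known:

- for $n=2$ (Abhyankar [Ab]) and $n=3$ (Cossart–Piltant [CP]);
- for $\delta=0$ (Knaf–Kuhlmann [KK1]; see also [Te], [Cu]);
- under separability hypotheses, when $K$ lies in the completion of a subfield with $\delta=0$ [KK2];
- after a finite extension of $K$ [KK2], which can be taken purely inseparable (Temkin [Te]).

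There are also results conditional on the absence of ramification defect [CM]. Knaf and Kuhlmann [KK3] record the problem as open above dimension three in June 2026. (The recent preprint [Ti] concerns resolution in general. We have not checked it and do not use it.)

**Theorem 1.1.** *Let $k$ be perfect of characteristic $p>0$. If $\delta(v)\le2$, then $v$ admits local uniformization. If $v$ has rank one, the given nonzero elements can moreover be made units times monomials in a regular system of parameters.*

There is no hypothesis on $n$, $p$, the value group, the residue field or the ramification defect. To our knowledge, even the case $\delta=1$ is new for $n\ge4$. For $n=3$ we obtain a new proof of the local uniformization theorem of [CP] over perfect fields. We do not prove the case $\delta\ge3$.

**Corollary 1.2.** *Let $k$ be perfect.*

1. *If $n=4$, every valuation admits local uniformization, except possibly those of rational rank one with $Kv/k$ algebraic.*
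2. *If $\delta(v)\le2$, then $K$ is unramified over a purely transcendental extension of $k$.*
3. *If $\delta(v)\le2$ and $K'/K$ is a finite extension of valued fields, then $\Omega_{\mathcal O_{K'}/\mathcal O_K}$ is a direct limit of cokernels of $n\times n$ Jacobian matrices.*

Part 1 is immediate, and part 2 follows from (5.1) below. Part 3 holds because the pairs $R\subset R'$ of essentially smooth local subrings of $\mathcal O_K\subset\mathcal O_{K'}$ are cofinal.

**Method.** As Temkin observed [Te, §1.3], the essential task is to uniformize $F(f^{1/p})$ once $F$ is uniformized. We do this by making the differential $df$ monomial. We approach $v$ through monomial valuations, so that the initial form of $f$ modulo $p$-th powers is a polynomial in only $\delta$ variables, whatever $n$ is.

Section 3 shows that this polynomial eventually stops changing. It uses the order of $df$, as in Giraud [Gi] and Cossart [Co], and the first slope of Hironaka's polygon [Hi]. The use of weights is in the spirit of [ATW]. Since the value group can be dense, the process might still continue forever in ever smaller steps. Lemma 4.2 excludes this by placing the times of these steps in a bounded region of a lattice.

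Besides standard facts, we use [KK1] and one theorem of Temkin on analytic curves. Both are stated in §5.3.

## 2. Charts

Let $F/k$ be a function field with a nontrivial real valuation $v$. Let $\Gamma\subset\mathbb R$ be the $\mathbb Q$-span of its value group, and put $r=\dim\Gamma$ and $\delta=\delta(v)$.

**Definition 2.1.** A *chart* $(B,z,x,\rho)$ of $F$ consists of the following.

- A local ring $B$, essentially of finite type over $k$, with fraction field $F$ and dominated by $\mathcal O_v$. We require $Fv$ to be algebraic over the residue field $\kappa$ of $B$.
- Elements $z_1,\dots,z_r,x_1,\dots,x_\delta\in F^\times$ such that the $v(z_i)$ form a basis of $\Gamma$.
- Numbers $\rho_j\in\Gamma$ with $\rho_j\le v(x_j)$.

A *monomial* is $z^ax^b$ with $a\in\mathbb Z^r$ and $b\in\mathbb N^\delta$. Its *weight* is $\sum a_iv(z_i)+\sum b_j\rho_j$. We require that $\mathfrak m_B$ be generated by monomials of positive weight.

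The chart is *regular* if $B$ is regular with parameters $z,x$. A chart $(B',z',x',\rho')$ *refines* $(B,z,x,\rho)$ if $B\subset B'$ and each $z_i$ is a unit of $B'$ times a Laurent monomial in $z'$.

Adjoining finitely many monomials of positive weight to $B$ and localizing at the centre of $v$ gives another chart. We call this *enlarging* $B$, and do it freely. We may also increase $\rho_j$ up to $v(x_j)$.

### Expansions

Let $Q$ be the monoid generated by the exponents of a finite set of monomial generators of $\mathfrak m_B$. A coefficient field gives a surjection $\kappa[[Q]]\to\widehat B$. The source is a domain of dimension at most $r+\delta=\dim B$, so this is an isomorphism. After enlarging $B$, we assume that $Q$ is saturated in $\mathbb Z^{r+\delta}$.

Thus each $g\in B[z^{\pm1},x]$ has an expansion with finitely many terms below any given weight. The least weight $w(g)$ defines a valuation $w$ of $F$. The terms of least weight form
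$$\operatorname{in}(g)\in G:=\kappa[z^{\pm1},x].$$
The word *homogeneous* will always refer to the grading by weight.

Let $M_i$ be the monomials in the expansion of $g\in B$ that are minimal for divisibility in $Q$. They are finite in number. By faithful flatness,
$$g=\sum u_iM_i,\qquad u_i\in B^\times, \tag{2.1}$$
where the residue of $u_i$ is the coefficient of $M_i$. This gives the following principle.

**(2.2)** *Suppose that a valuation $w'$ of $F$, of any rank, dominates $B$, and that the $w'$-initial forms of $z,x$ are algebraically independent over $\kappa$. Then the $w'$-initial form of $g$ is the sum of the terms of its expansion of least $w'$-value.*

Formula (2.1) also shows that $v\ge w$ on $B[z^{\pm1},x]$. Let $\mathfrak q$ be the kernel of $G\to\operatorname{gr}_vF$, so that $v(g)>w(g)$ if and only if $\operatorname{in}(g)\in\mathfrak q$. Put
$$L=\kappa(z),\qquad\mathfrak m=\mathfrak qL[x].$$
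We call $\mathfrak m$ the *centre*.

Write $P\equiv P'$ if $P-P'$ is a $p$-th power. A term is *reduced* if it is not a $p$-th power.

If $f\in B\setminus F^p$, its expansion has a reduced term, because $B[f^{1/p}]$ is analytically reduced. Hence there is $h\in B$ such that $\operatorname{in}(f-h^p)$ is not a p-th power. We denote this initial form by $[f]$. It is well defined up to $\equiv$.

### Changing charts

**Lemma 2.2.** *Replace $x_j$ by $x_j+\sum u_iM_i$, where $u_i\in B$ and the $M_i$ are monomials of weight at least $\rho_j$ not involving $x_j$. After adjoining finitely many new monomials to $B$ and localizing, we obtain a refining chart with the same $\rho$, $\kappa$ and $w$.*

*Proof.* Each generator of $\mathfrak m_B$ is a $B$-linear combination of new monomials of at least the same weight. Adjoin these, and apply (2.2) to $w$. ∎

Let $T$ be the local ring of $L[X,U]$ at a maximal ideal, with residue field $L'$ and regular parameters $\xi,\eta$. For rational $\sigma\ge1$, let $\operatorname{ord}_{\xi,\sigma}$ be the monomial valuation giving $\xi,\eta$ the values $\sigma,1$. It does not depend on $\eta$. We identify its graded ring with $L'[X,U]$.

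For $P\in T\setminus T^p$, choose $h$ maximizing $\operatorname{ord}_{\xi,\sigma}(P-h^p)$. A maximum exists because $P$ has a nonzero derivative. The initial form of $P-h^p$ is the *reduced $(\xi,\sigma)$-form* of $P$, again defined up to $\equiv$.

**Lemma 2.3.** *The centre $\mathfrak m$ of a chart is a maximal ideal. Moreover:*

1. *Every chart has a regular refinement.*
2. *Let $\delta=2$, let $\xi$ be a homogeneous regular parameter of $L[x]_{\mathfrak m}$, let $\sigma\ge1$ be rational, and let $f\in B\setminus F^p$. There is a refinement with $\rho'_j<v(x'_j)$ in which the new $[f]$ is the reduced $(\xi,\sigma)$-form of the old $[f]$.*

In part 2, the variables $X,U$ are determined up to scaling, or up to a linear change if $\sigma=1$.

*Proof.* Let $H=\{j:v(x_j)=\rho_j\}$. The group of Laurent monomials in $z$ and the $x_j$, $j\in H$, has a basis $z'_1,\dots,z'_r,(y_j)_{j\in H}$ with $v(y_j)=0$. The residues of the $y_j$ are algebraic over $\kappa$. They define a maximal ideal $(\psi_j)_{j\in H}$ of $\kappa[y^{\pm1}]$, with residue field $\kappa'$.

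After inverting the $x_j$ with $j\in H$, the ideal $\mathfrak q$ is generated by the $\psi_j$ and the $x_j$ with $j\notin H$. So $\mathfrak m$ is maximal, with residue field $L'=\kappa'(z')$.

Let $B_1$ be the localization of $B[y^{\pm1}]$ at the centre of $v$. Let $x'_j$ lift $\psi_j(y)$ for $j\in H$, and put $x'_j=x_j$ otherwise. Then $\mathfrak m_{B_1}$ is generated by the $x'_j$ with $j\in H$, together with monomials in $z',x'$ of positive $w$-value.

For part 1, first increase $\rho$ to $v(x)$. Then $\mathfrak m_{B_1}$ is generated by $x'$ and finitely many monomials in $z'$ of positive value. By Perron's algorithm [Za], we can choose $z'$ with positive values so that these monomials have nonnegative exponents. The localization of $B_1[z']$ then has maximal ideal $(z',x')$, so it is regular.

For part 2, the forms $\operatorname{in}(x'_1),\operatorname{in}(x'_2)$ are regular parameters at $\mathfrak m$. After renumbering, so are $\xi,\operatorname{in}(x'_2)$. Add to $x'_1$ successively terms $u\,z'^a(x'_2)^N$ of the same $w$-value, with $u\in B_1^\times$ and $1\le N\le\sigma$. In this way we make $\operatorname{in}(x'_1)$ a unit multiple of $\xi$ modulo $\mathfrak m^{\lfloor\sigma\rfloor+1}$.

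Consider the lexicographically ordered valuation
$$w^+(g)=\bigl(w(g),\operatorname{ord}_{\xi,\sigma}\operatorname{in}(g)\bigr).$$
It dominates $B_1$. The generators of $\mathfrak m_{B_1}$ are $B_1$-linear combinations of monomials in $z',x'$ of positive $w^+$-value. Adjoin these monomials and localize to obtain $B'$.

For small $\varepsilon>0$ in $\Gamma$, put $\rho'=w(x')+\varepsilon(\sigma,1)$. Then $(B',z',x',\rho')$ is a refining chart with $\rho'_j<v(x'_j)$, and $w^+$ dominates $B'$. By (2.2), any fixed element of $F$ has the same initial form in this chart as for $w^+$, once $\varepsilon$ is small.

Finally, the $p$-th powers subtracted from $[f]$ to obtain its reduced $(\xi,\sigma)$-form can be taken homogeneous, so their roots lift to $F$. Apply the preceding observation to the resulting element $f-h^p$. ∎

## 3. Polynomials in two variables modulo $p$-th powers

In this section $L$ is any infinite field of characteristic $p$. The *derivatives* of $P\in L[X,U]$ are $\partial_XP$, $\partial_UP$, and the $\partial P$ for derivations $\partial$ of $L$ acting on the coefficients.

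Suppose that $P$ is not a $p$-th power, and let $\mathfrak m$ be a maximal ideal with residue field $L'$. Let $P_m$ be the reduced form of $P$ for $\sigma=1$, and let $m$ be its degree. Let $\nu$ be the least order at $\mathfrak m$ of a derivative of $P$.

Thus $\nu$ is the order of $dP$ in the free module of absolute differentials. A basis of this module modulo $\mathfrak m$ consists of $d\xi$, $d\eta$ and the differentials of lifts of a $p$-basis of $L'$. Therefore
$$\nu=m\ \text{ if }P_m\in L'[X^p,U^p],\qquad\nu=m-1\ \text{ otherwise.}\tag{3.1}$$

### 3.1. Models and steps

We distinguish three kinds of terms $cU^jX^d$ with $c\ne0$ and $d\ge2$.

| Kind | Conditions | $(m,\nu)$ at the origin |
|---|---|---|
| (a) | $j=0$, $p\nmid d$ | $(d,d-1)$ |
| (b) | $j=0$, $p$ divides $d$, $c\notin L^p$ | $(d,d)$ |
| (c) | $j=1$, $p$ divides $d$ | $(d+1,d)$ |

A *model* is a polynomial $P_0$, together with degrees for $(X,U)$, of one of the following types.

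- **Type A.** A form of degree $m\ge2$ that is not a $p$-th power and is not congruent, in any linear coordinates, to a term in the table. The degrees are $(1,1)$, and we put $\sigma=1$.
- **Type (a), (b) or (c), of slope $1<\sigma<\infty$.** A polynomial
$$P_0=cU^jX^d+\sum_{i=1}^dc_iU^{j+\sigma i}X^{d-i}$$
whose leading term has that kind, and which is not congruent to $cU^j(X-\gamma)^d$ for any $\gamma\in L[U]$. The degrees are $(\sigma,1)$.
- **Type (a), (b) or (c), of slope $\sigma=\infty$.** The term $cU^jX^d$ itself, with degrees $(1,0)$.

**(3.2)** *The derivatives of degree $\nu$ of a model of type A are not all multiples of $\ell^\nu$ for one linear form $\ell$.*

Indeed, suppose they are multiples of $X^\nu$. If $\nu=m$, every coefficient except that of $X^m$ is a $p$-th power, which gives kind (b). If $\nu=m-1$, Euler's formula gives $mP_0=X^\nu(\alpha X+\beta U)\ne0$, so $p\nmid m$. For $\beta=0$ this is kind (a). For $\beta\ne0$, the condition on $\partial_XP_0$ forces $p\mid\nu$, which gives kind (c).

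Put $\iota(P_0)=(m,t,\sigma)$, where $t=0$ for type A, $t=1$ for types (b) and (c), and $t=2$ for type (a). Finite slopes lie in $\frac1{m!}\mathbb N$, so these triples are well ordered lexicographically.

**The attached model.** To a pair $(P,\mathfrak m)$ with $m\ge2$ we attach a model over $L'$ with the same $m$ and $\nu$.

If $P_m$ has type A, take $P_m$. Otherwise choose $\xi$ so that $P_m\equiv cU^jX^d$ is in the table. This term is the reduced $(\xi,\sigma)$-form for $\sigma$ slightly greater than $1$. Increase $\sigma$ until that form changes. If the new form is congruent to $cU^j(X-c'U^\sigma)^d$, replace $\xi$ by a lift of $X-c'U^\sigma$ and continue. If not, it is the attached model. If the procedure never produces such a form, attach $cU^jX^d$ with slope $\infty$.

**Steps.** A *step* from a model $P_0$ consists of a polynomial
$$P=P_0+(\text{terms of lower degree})$$
and a maximal ideal $\mathfrak m$ at which $P$ has $m\ge2$. Degrees are those of the model. If $\sigma=\infty$, we require $U\in\mathfrak m$. Primes denote the invariants of the attached model.

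The step is *stationary* if $\nu'=\nu$, $L'/L$ is separable, and $\iota'\ge\iota$. The *successor* is $P_0$ for a stationary step, and is the attached model otherwise.

A *shift* is a substitution $(X,U)\mapsto(X+\gamma(U),U+u_0)$ with $u_0\in L$ and $\deg\gamma<\sigma$. If $\sigma=\infty$ we require $u_0=0$. Shifts form a group and preserve the part of highest degree of a polynomial.

### 3.2. The order of the differential

**Lemma 3.1.** *Let $\psi,\gamma\in L[U]$ and $e=\deg\psi$. Suppose that $eN>\max(\sigma,\deg\gamma)$. If $g\in(X-\gamma,\psi^N)^\nu$ has degree at most $\sigma\nu$ for the degrees $(\sigma,1)$, then $g$ is a constant multiple of $(X-\gamma)^\nu$. If $g\neq0$, then $\deg\gamma\le\sigma$.*

*Proof.* For $i\ge1$, the coefficient of $(X-\gamma)^{\nu-i}$ is divisible by $\psi^{Ni}$ and has degree less than $eNi$. So it vanishes. ∎

For a step from a model of type (a), (b) or (c), put $g=\partial P$. Here $\partial$ is respectively $\partial_X$, a derivation of $L$ with $\partial c\ne0$, or $\partial_U$. The polynomial $P$ has $X$-degree $d$. The polynomial $g$ has $X$-degree $\nu$, with constant leading coefficient.

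Say that $P$ is *aligned along* a regular parameter $\xi$ if all its derivatives lie in $(\xi^\nu)+\mathfrak m^{\nu+1}$.

**Lemma 3.2.** *In every step $\nu'\le\nu$. Suppose that $\nu'=\nu$.*

1. *If $P_0$ has type A, then $L'=L$ and $P$ is not aligned.*
2. *Otherwise $\mathfrak m=(\psi(U),X-\gamma(U))$ with $\psi$ irreducible. If $P$ is aligned along $\xi$, then $\xi,\psi$ are regular parameters.*

*Proof.* Write $\mathfrak m=(\psi(U),\chi(X,U))$ with $\chi$ monic in $X$.

If $P_0$ is not of type A, reduce $g$ modulo $\psi$. The result has degree $\nu$. So $g$ has order at most $\nu$, and equality forces $\deg_X\chi=1$. In that case the initial form of $g$ involves $\chi^\nu$, which proves part 2.

In type A, use $\partial_X,\partial_U$ if $\nu=m-1$, and the derivations of $L$ if $\nu=m$. The resulting derivatives of $P$ have total degree at most $\nu$ and are not all zero. Hence $\nu'\le\nu$. Suppose they all lie in $\mathfrak m^\nu$.

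If $\deg_X\chi\ge2$, each is divisible by $\psi$, and by induction is a constant multiple of $\psi^\nu$. If $\deg_X\chi=1$ and $\deg\psi\ge2$, Lemma 3.1 applies with $\sigma=N=1$. Both cases contradict (3.2). So $\mathfrak m$ is rational, and these derivatives are translates of those of $P_0$. By (3.2), $P$ is not aligned. ∎

### 3.3. Stationary steps

**Lemma 3.3.** *A shift $\Phi$ with $P_0\circ\Phi\equiv P_0$ fixes the origin.*

*Proof.* Suppose that $\Phi(0)=(x_0,u_0)\ne0$. All derivatives of $P_0$ have order at least $\nu$ at this point. In type A this contradicts (3.2).

In the other types, $\partial P_0(X,0)$ is a nonzero multiple of $X^\nu$. So $u_0\ne0$, and $\sigma<\infty$. The derivatives are quasi-homogeneous, so they have order at least $\nu$ along the $\mathbb G_m$-orbit of the point. They are therefore divisible by the $\nu$-th power of the equation of its closure. Since $\deg_X\partial P_0=\nu$, this curve is $X=c'U^\sigma$ with $c'\in L$, where $c'=0$ unless $\sigma$ is an integer.

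After a substitution we may assume that $X^\nu$ divides all derivatives. Since $P_0\not\equiv cU^jX^d$, the only possibility is type (a) with
$$P_0\equiv cX^d+c_1U^\sigma X^{d-1},\qquad p\mid d-1,$$
where $c_1U^\sigma$ is not a $p$-th power. Some derivative of $c_1U^\sigma$ is then nonzero at $u_0$. So the form $P_m$ at $(0,u_0)$ has degree $d-1$, or equals $X^{d-1}(cX+\beta U)$ with $\beta\ne0$. But the existence of $\Phi$ forces it to be a multiple of the $d$-th power of a linear form. ∎

**Lemma 3.4.** *In a stationary step $L'=L$, and there is a shift $\Phi$ sending the origin to $\mathfrak m$ with $P\circ\Phi\equiv P_0$.*

*Proof.* First let $L'=L$, and translate $\mathfrak m$ to the origin. The reduced terms of $P_0$ still occur in $P$, so $m'\le m$. Hence $m'=m$. In type A this already gives $P\equiv P_0$.

Otherwise $P_m$ contains $cU^jX^d$ and has $X$-degree at most $d$. Since $t'\ge t$, the table shows that the attached model has the same type as $P_0$, and that its parameter can be written $\xi=X-\gamma(U)$ with $\gamma(0)=0$. Also $\sigma'\ge\sigma$.

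Suppose $\sigma<\infty$. Every reduced term of $P(X+\gamma,U)$ has degree at least $j+\sigma d$. This remains true when we delete from $\gamma$ its terms of degree at least $\sigma$. Then $P(X+\gamma,U)$ is $P_0$ plus terms of lower degree, so it is congruent to $P_0$.

Suppose $\sigma=\infty$. The successive parameters converge to $X-\gamma$ with $\gamma\in L[[U]]$, and $P\equiv cU^j(X-\gamma)^d$ in $L[[U]][X]$. So the polynomial $g$ is a constant multiple of $(X-\gamma)^\nu$. Thus $\gamma^q$ is a polynomial, where $q$ is the largest power of $p$ dividing $\nu$. Hence $\gamma$ is a polynomial.

In general, Lemma 3.2 lets us assume that $P_0$ is not of type A. Extend scalars to a Galois closure of $L'/L$. Reduced terms remain reduced. Also $P_0$ remains a model, since a $\gamma$ with separable coefficients and $(X-\gamma)^\nu\in L[X,U]$ lies in $L[U]$. The preceding argument gives a shift for each point above $\mathfrak m$. By Lemma 3.3 these points coincide, so $L'=L$. ∎

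### 3.4. Termination

**Proposition 3.5.** *In an infinite sequence of steps, each starting from the successor of the previous one, all but finitely many are stationary.*

*Proof.* By Lemma 3.2 we may assume that $\nu$ is constant. A nonstationary step with $L'/L$ separable decreases $\iota$. So it suffices to show that there are finitely many *inseparable* steps.

**Notation.** Consider a step from a model not of type A. Write $\mathfrak m=(\psi,X-\gamma)$ and $e=\deg\psi$. The step is inseparable exactly when $\partial_U\psi=0$. In that case $p\mid e$ and $\sigma<\infty$. Expand
$$P=\sum_{i=0}^da_i(U)(X-\gamma)^{d-i}.$$
Put $o_i=\operatorname{ord}_\psi a_i$ if $p\nmid d-i$. Put $o_i=\sup_h\operatorname{ord}_\psi(a_i-h^p)$ if $p\mid d-i$. The reduced $(X-\gamma,\sigma')$-form of $P$ consists of terms $U^{o_i}X^{d-i}$ for those $i$ minimizing $o_i+\sigma'(d-i)$.

If $P$ is aligned along $\xi$, Lemma 3.2 allows us to replace $\xi$ by some $X-\gamma$, to any prescribed order.

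If $o_i$ is finite, then
$$e(o_i-1)\le\deg a_i,\qquad\text{and}\qquad e\,o_i\le\deg a_i\ \text{ when }p\nmid d-i\text{ or }p\mid o_i.\tag{3.3}$$
For $p\mid d-i$, this follows by taking a nonzero derivative of $a_i$.

If $\sigma<\infty$, then for every choice of $\gamma$,
$$\deg a_i\le j+i\max(\sigma,\deg\gamma),\qquad\text{and some }o_i\text{ with }i\ge1\text{ is finite.}\tag{3.4}$$
Indeed, if none were finite, then $P\equiv a_0(X-\gamma)^d$. Looking at $g$ gives $\deg\gamma\le\sigma$. The part of highest degree then contradicts the definition of a model.

**Type (a).** If the successor has type (a), then $P$ is aligned. By Lemma 3.2, $P_0$ is not of type A and $d\ge\nu+1$. So $P_0$ also has type (a). Thus the models of type (a) form an initial segment of the sequence.

We claim that an inseparable step within this segment decreases $\sigma$. Otherwise $o_i\ge\sigma i$ for all $i$, for a suitable $\gamma$. Then $g\in(X-\gamma,\psi^{\lfloor\sigma\rfloor})^\nu$. Since $e\lfloor\sigma\rfloor>\sigma$, Lemma 3.1 gives
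$$g=dc\,(X-\gamma_0)^\nu,\qquad\deg\gamma_0\le\sigma.$$
As $g(\gamma,U)=a_{d-1}$ has order at least $\sigma\nu$, we get $\operatorname{ord}_\psi(\gamma-\gamma_0)\ge\sigma$. So we may take $\gamma=\gamma_0$.

By (3.4), some $i\ge1$ satisfies $\deg a_i\le\sigma i\le o_i<\infty$, and $o_i>1$. The first inequality of (3.3) forces $e=o_i=2$. Then $p=2$, and the second inequality gives a contradiction. This proves the claim. So the segment contains finitely many nonstationary steps, and we may assume from now on that type (a) does not occur.

**An integer invariant.** Put $\epsilon_i=0$ if $p\mid i$, and $\epsilon_i=1$ otherwise. For a model of type (b) or (c), let $N$ be the largest integer such that every reduced term $U^lX^{d-i}$ with $i\ge1$ satisfies
$$l\ge Ni+\epsilon_i.$$
Then $N\ge1$. Put $N=\infty$ if $\sigma=\infty$, and $N=1$ for type A.

*Claim.* In a step from type (b) or (c), let $M\ge1$ be an integer. Suppose that, for some $\gamma$,
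$$o_i\ge Mi+\epsilon_i\quad\text{for all }i\ge1.\tag{$C_M$}$$
Then $eM\le N$.

We may assume $\sigma<\infty$. Since $p\mid d$, the condition is unchanged on adding a multiple of $\psi^M$ to $\gamma$. So take $\deg\gamma<eM$. If $o_i$ is finite, then $\deg a_i\ge e(Mi+\epsilon_i)$. For $p\mid i$ this holds because a nonzero derivative of $a_i$ is divisible by $\psi^{Mi}$.

If $\deg\gamma\ge\sigma$, then
$$\deg a_i\le j+i(eM-1)<e(Mi+\epsilon_i)\qquad(i\ge1),$$
contradicting (3.4). So $\deg\gamma<\sigma$. Each reduced term $c_iU^lX^{d-i}$ of $P_0$ then supplies the leading term of $a_i$, and $o_i$ is finite. Hence $l\ge eMi+\epsilon_i$, which proves the claim.

Condition $(C_M)$ holds in the following cases.

- **$M=1$.** For $p\mid i$, use $m'\ge\nu=d$. For $p\nmid i$, use $\partial_XP\in\mathfrak m^d$. In particular $e\le N$.
- **The attached model has type (b), and $2\le M\le N'$.** The reduced $(\xi,M)$-form of $P$ then has degree $Md$ and lies in $L'[X^p,U^p]$. So, up to a $p$-th power, $P\in(\xi^d)+\mathfrak m^{d+2}$. Thus $P$ is aligned, and $(C_M)$ follows.
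- **The attached model has type (c), and $M\le\sigma'$.** Here $P$ is aligned and $o_i\ge1+\sigma'i$.

A step from type A has $e=1$ and is not aligned. So its successor has type A, or type (b) with $N'=1$. In all cases we conclude that
$$eN'\le N\quad\text{whenever the successor has type A or (b).}\tag{3.5}$$

**Runs of type (c).** A step between two models of type (c) is separable. Indeed, here $a_0=cU+c_0$. If $\partial_U\psi=0$, then $\partial_U$ descends to $L'$ and does not kill $a_0$. So $o_0=0$, which excludes a successor of type (c). Hence, within a run of models of type (c), each nonstationary step decreases the slope.

Unless the run begins the sequence, it is entered from a model of type (b). This step increases $m$, so it is inseparable, by Lemma 3.4. Let $N,e,\sigma,\sigma'$ refer to this entering step. We show that every model in the run has invariant $N^*<N$.

The claim gives $\lfloor\sigma'\rfloor\le N/e$. A model of type (c) and slope $\sigma^*$ has $N^*\le\sigma^*+1/p$. Therefore
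$$N^*\le\lfloor N/e\rfloor+1.$$
As $2\le e\le N$, this is less than $N$ unless $N=e=p=2$.

In that remaining case, $\sigma\le3$ and $\sigma'<2$. We may reduce $\gamma$ modulo $\psi^2$, so that $\deg a_i\le3i$. For some $i\ge1$, (3.3) and (3.4) give
$$1+\sigma'i\le o_i\le1+3i/2.$$
Thus $\sigma'\le3/2$. A model of type (c) with slope at most $3/2$ and $N^*\ge2$ must have slope $3/2$ and a reduced term $U^4X^{d-2}$. It would therefore be the first model of the run, and $o_2=4$. Then (3.3) gives $8\le\deg a_2\le6$, which is absurd. So $N^*=1$.

Together with (3.5), this shows that $N$ is nonincreasing along the models of types A and (b). It drops strictly between two consecutive such models whenever an inseparable step intervenes. An initial or final run of type (c) contributes at most one further inseparable step. So there are finitely many inseparable steps. ∎

## 4. A normal form modulo $p$-th powers

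**Theorem 4.1.** *Let $(B,z,x,\rho)$ be a chart with $\delta\le2$, and let $f\in B\setminus F^p$. There is a refinement in which $[f]\equiv cz^a$ or $[f]\equiv cz^ax_1$, with $c\in\kappa^\times$.*

*Proof for $\delta=2$.* Write $(X,U)=(x_1,x_2)$, and consider $[f]$ at the centre. If $m\le1$, then Lemma 2.3 with $\sigma=1$ finishes the proof.

Otherwise form the attached model. Its parameters $\xi$ can be chosen homogeneous. Indeed, each polynomial $X$ or $X-c'U^\sigma$ used in the construction divides a nonzero homogeneous derivative of a reduced form, so it is homogeneous up to a scalar. By Lemma 2.3, we pass to a refinement with $\rho_j<v(x_j)$ in which $[f]$ is a model $P_0$. For slope $\infty$, we apply the lemma with a finite slope at which the form is $cU^jX^d$.

Let $\omega=(\omega_1,\omega_2)$ be integers proportional to the degrees of the model. Let $W$ be the $\omega$-degree of $P_0$. Then
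$$W>\omega_1\ge\omega_2\ge0.$$
Replace $\rho$ by $\rho+s\omega$, and increase the *time* $s\in\Gamma$. The weight of a term grows at a rate equal to its $\omega$-degree. Stop at the first time when either some $\rho_j$ reaches $v(x_j)$, or a reduced term of lower degree reaches the weight of $P_0$. This time is positive and lies in $\Gamma$.

Now $[f]=P$ is $P_0$ plus terms of lower degree, and
$$P\not\equiv P_0\quad\text{or}\quad\mathfrak m\ne(X,U).\tag{4.1}$$
If $\sigma=\infty$, then $U\in\mathfrak m$. If $m\le1$ at $\mathfrak m$, we finish as before. Otherwise $(P,\mathfrak m)$ is a step.

If the step is not stationary, pass to its successor by Lemma 2.3.

If it is stationary, use the shift of Lemma 3.4. It is homogeneous, because it was constructed from the homogeneous data $\mathfrak m$ and $\xi$. Lift its coefficients to $B$ and apply Lemma 2.2 to each variable. We regain $[f]\equiv P_0$ and $\rho_j<v(x_j)$, without changing $z$, $\kappa$ or $w$. Then continue increasing $s$. By (4.1) and Lemma 3.3,
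$$P\not\equiv P_0\quad\text{at every stationary step.}\tag{4.2}$$

By Proposition 3.5, if the process does not finish, it eventually consists of stationary steps. The next lemma excludes this. During a run of stationary steps we always lift coefficients to the ring $B_0$ at the start of the run. This is possible since $\kappa$ is fixed.

**Lemma 4.2.** *A run of stationary steps is finite.*

*Proof.* Suppose the run starts at time $0$ and has steps at times $s_1<s_2<\cdots$. Let $w_s$ be the valuation at time $s$. The weight of $P_0$ is $\mu(s)=\mu(0)+Ws$. Use one coefficient field of $\widehat B_0$ for all expansions.

*The times are bounded.* Choose a $k$-derivation $\partial$ of $F$ with $\partial f\ne0$. After clearing denominators, it preserves $B_0$ and $B_0[z^{\pm1},x]$. Each later ring $B[z^{\pm1},x]$ is a localization of the latter, so $\partial$ preserves it too.

Let $C(s)\ge0$ be least such that $w_s(\partial g/g)\ge-C(s)$ for all $g\in F^\times$. By (2.1), it suffices to test units of $B$, the $z_i$ and the $x_j$. So $C(0)$ is finite.

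Between two steps, $w_s$ is nondecreasing on $B[z^{\pm1},x]$, and $w_s(x_j)$ grows at rate at most $\omega_1$. A shift does not change $w_s$. Hence $C(s)\le C(0)+\omega_1s$. Since $\partial$ kills $p$-th powers,
$$v(\partial f)\ge w_s(\partial f)\ge\mu(0)-C(0)+(W-\omega_1)s.$$
So the $s_i$ converge to a real number $s_\infty$.

*Terms of high degree stay negligible.* Choose $\lambda>0$ such that, at time $0$, the generators of $\mathfrak m_{B_0}$ have weight at least $\lambda$, and the reduced terms of $f-P_0$ have weight at least $\mu(0)+\lambda$.

A lifted coefficient differs from its representative in the coefficient field by an element of $\mathfrak m_{B_0}\widehat B_0$. This error has weight at least $\lambda$ at all times. All reduced terms of $f$ have weight at least $\mu(s)$. Consequently:

**(4.3)** *Modulo $p$-th powers and terms of weight at least $\mu(s_i)+\lambda$, the coordinate change at time $s_i$ acts on the expansion of $f$ as the exact shift.*

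The exact shift preserves weights, and replaces a term by itself plus terms of lower degree. Between steps, terms of degree at least $W$ gain weight at least as fast as $P_0$. By induction, at every time $s$, each reduced term of $f-P_0$ of degree at least $W$ has weight at least $\mu(s)+\lambda$.

*The times lie in a finite set.* Start from a time so late that $W(s_\infty-s)<\lambda$. Call a reduced term *near* if its current weight is at most $\mu(s_\infty)$. There are finitely many near terms. Each belongs to $P_0$ or has degree less than $W$. No term becomes near between steps. By (4.3), each near term after a shift arises from a near term before it.

For a term $E$ of degree $D<W$, define $\tau(E)$ by
$$(\text{weight of }E\text{ at time }s)-\mu(s)=(W-D)(\tau(E)-s).$$
Let $\Lambda\subset\Gamma$ be the group generated by the values of $z$ and the initial $\rho_j$. Then $\tau(E)\in\frac1{W!}\Lambda$.

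Regard $\Lambda$ as a lattice in the real vector space $\Lambda\otimes_{\mathbb Z}\mathbb R$. Let $\Pi$ be the convex hull, in that space, of the $\tau(E)$ for the near terms of degree less than $W$ at our starting time. We show inductively that all later $\tau(E)$ of such terms, and all later $s_i$, lie in $\Pi$.

By (4.2), $s_i=\tau(E)$ for some near term $E$, so $s_i\in\Pi$. Let $E'$, of degree $D'<W$, arise from a near term in the shift at time $s_i$. If that term belongs to $P_0$, then $\tau(E')=s_i$. Otherwise call it $E$, and let $D\ge D'$ be its degree. Since $E$ and $E'$ have equal weights at time $s_i$,
$$\tau(E')=s_i+\frac{W-D}{W-D'}\bigl(\tau(E)-s_i\bigr).$$
This is a rational convex combination of $s_i$ and $\tau(E)$, so it lies in $\Pi$.

The set $\Pi\cap\frac1{W!}\Lambda$ is finite. This contradicts $s_1<s_2<\cdots$. ∎

*Proof of Theorem 4.1 for $\delta\le1$.* For $\delta=0$ there is nothing to prove. For $\delta=1$, use the same process without the variable $U$. The proof of Lemma 2.3(2) applies with no choice of $\xi$ or $\sigma$. The models are the terms $cX^d$ of kinds (a) and (b).

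In a step, $P$ has degree $d$ and a derivative of degree $\nu$. So $\nu'\le\nu$, and equality forces a rational centre $X=x_0$. In that case $m'\le m$. If also $m'=m$, then $P\equiv c(X-x_0)^d$, which is congruent to $P_0$ only when $x_0=0$. So eventually every step is given by a shift and satisfies (4.2). Lemma 4.2 applies unchanged. ∎

## 5. Proof of Theorem 1.1

Until §5.4, all valuations are nontrivial and real, with $\delta\le2$.

### 5.1. Consequences of the normal form

**Proposition 5.1.** *If $F$ has a chart, then both assertions of Theorem 1.1 hold for $F$.*

*Proof.* Fix $f_0\in B\setminus F^p$. For $0\ne g\in B$, apply Theorem 4.1 to $f_0g^p$. We have
$$[f_0g^p]\equiv[f_0]\operatorname{in}(g)^p.$$
A nonzero derivative of this polynomial has degree at most one in $x$ and is divisible by $\operatorname{in}(g)^p$. So $\operatorname{in}(g)=cz^a$. By (2.1), after enlarging $B$, the element $g$ is a unit times $z^a$. This property survives refinement.

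Apply this to numerators and denominators of the given nonzero elements of $\mathcal O_v$. Each element becomes a unit times a monomial in $z$ of nonnegative value. Enlarge $B$ to contain these monomials, and take a regular refinement. ∎

**Proposition 5.2.** *If $F$ has a chart, so does every finite purely inseparable extension of $F$.*

*Proof.* It suffices to treat $F(f^{1/p})$ with $f\in B\setminus F^p$. Apply Theorem 4.1 and subtract a $p$-th power, so that $\operatorname{in}(f)$ is a reduced term $cz^a$ or $cz^ax_1$.

In the first case, after enlarging $B$, we have $f=uz^a$ with $u$ a unit. If $a\in p\mathbb Z^r$, the residue of $u$ is not a $p$-th power. Then $B[u^{1/p}]$ gives a chart with the same $z,x,\rho$.

If $a\notin p\mathbb Z^r$, say $p\nmid a_1$, raise $f$ to a power prime to $p$ and multiply by a $p$-th power to arrange $a_1=1$. We may then replace $z_1$ by whichever of $f^{\pm1}$ has positive value, and adjoin it to $B$. Now $B[z_1^{1/p}]$ gives a chart, with $z_1^{1/p}$ in place of $z_1$.

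In the second case, use (2.1). After enlarging $B$, the terms divisible by $x_1$ add up to a unit times $z^ax_1$. Lemma 2.2 absorbs the other terms into $x_1$. So $f=uz^ax_1$, and we may replace $(x_1,\rho_1)$ by $(f,w(f))$. Then $B[f^{1/p}]$ gives a chart, with $(f^{1/p},w(f)/p)$ in place of $(x_1,\rho_1)$. ∎

### 5.2. Unramified extensions

A finite extension of valued fields is *unramified* if it lies in the strict henselization. Equivalently, it is generated by a root $\alpha$ of a monic polynomial $h$ over the valuation ring, with $h'(\alpha)$ a unit. The local structure theorem for unramified algebras gives:

**(5.1)** *If a local domain $S$ dominated by $v$ is essentially of finite type and unramified over a subring $C$, then $\operatorname{Frac}S$ is unramified over $\operatorname{Frac}C$.*

This applies to a regular local ring $S$ essentially of finite type over $k$, with $C=k[y]$. Here $y$ consists of regular parameters and lifts of a separating transcendence basis of the residue field.

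**Lemma 5.3.**

1. *If $F$ has a chart, so does every finite unramified extension of $F$.*
2. *Let $F_1/F$ be a finite extension inside the henselization $F^h$. If $F_1$ has a chart, so does $F$.*

*Proof.* For part 1, Proposition 5.1 provides a chart containing the coefficients of $h$. The localization of $B[\alpha]$ at the centre of $v$ is a chart with the same $z,x,\rho$.

For part 2, assume $F_1\ne F$. Take a regular chart of $F_1$, and let $y=(t,z,x)$ be as above, with $t$ lifting a separating transcendence basis of its residue field. Then $F_1/k(y)$ is unramified. We perturb $y$ into $F$.

Write $F_1=F(\theta)$ with $\theta$ a root of a monic polynomial as above. After a translation, $v(\theta)>0$. Its equation can be written $\theta=\Psi(\theta)$, where $\Psi\in\mathcal O_F[T]$ has no linear term. Iterating $\Psi$ from $0$ gives $\theta_N\in F$ with
$$\theta-\theta_N\in\theta^{N+1}D,$$
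where $D$ is generated over $k$ by $\theta$ and the coefficients of $\Psi$.

Write the $y_i$ as polynomials in $\theta$ over $F$. A fixed power of $\theta$ multiplies their coefficients into $\mathcal O_{F_1}$; adjoin these products to $D$. Choose $\pi\in k(y)$ with $v(\pi)=v(\theta)$, and adjoin $\theta/\pi$ as well. The algebra $D\subset\mathcal O_{F_1}$ is finitely generated. For every $N$ there is a tuple $y'$ in $F$ with $y'-y\in\pi^ND$.

Write $F_1=k(y)(\alpha)$, with $h$ as in the definition of an unramified extension. Choose a finitely generated algebra $C\subset\mathcal O_{k(y)}$ containing $y$, $\pi$ and the coefficients of $h$. Take it so large that the localization $S$ of $C[\alpha]$ at the centre of $v$ contains $D$. Then $S$ is unramified over $C$.

We have $C\subset k[y][1/b]$ for some nonzero $b\in k[y]$. Since $v$ has rank one, we may adjoin $\pi^M/b$ to $C$ for some $M$, keeping this inclusion.

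For large $N$, the substitution $y\mapsto y'$ therefore defines a homomorphism $\varphi:C\to S$ congruent to the inclusion modulo $\pi^2S$. Let $\mathfrak p=C\cap\mathfrak m_S$. Nakayama's lemma gives $\varphi(\mathfrak p)S=\mathfrak m_S$, and the two maps agree on residue fields. So $S$ is unramified over $\varphi(C)$. By (5.1), $F_1$ is unramified over $k(y')$, and hence so is $F$.

In particular $y'=(t',z',x')$ is a transcendence basis. For large $N$, each $y'_i/y_i$ has residue $1$. So $k(t')[z',x']_{(z',x')}$ is a chart of $k(y')$. Apply part 1. ∎

### 5.3. Rank one

We use two published results.

**Knaf–Kuhlmann [KK1, Theorem 1.1].** *Over a perfect field, a valuation with $\delta=0$ admits local uniformization, with any finitely many given nonzero elements of its ring becoming units times monomials in regular parameters.*

**Temkin [Te, §3.2, Theorem 3.2.4].** *Consider a smooth Berkovich curve over a perfect, complete, nontrivially real-valued field of characteristic $p$. Every point of type 1 or 4 has a neighbourhood isomorphic to a closed disc over a finite extension of the ground field.*

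We need the following algebraic consequence of the second result.

**Lemma 5.4.** *Let $E\subset K$ be function fields with $\operatorname{trdeg}(K/E)=1$, $vK/vE$ torsion, and $Kv/Ev$ algebraic. There are a finite purely inseparable extension $E'/E$, a finite extension $M/E'$ inside $(E'K)^h$, and $x\in MK$, such that $MK\subset M(x)^h$.*

*Proof.* Let $\mathbf E$ be the perfect closure of $E$. The field $\mathbf EK$ is the function field of a smooth curve over $\mathbf E$. The valuation defines a point of type 1 or 4 on its analytification over the perfect field $\widehat{\mathbf E}$. Take the disc given by Temkin's theorem.

By Krasner's lemma, its field of constants is the completion of a finite separable extension $\mathbf M/\mathbf E$. This field embeds in the completion of $\mathbf EK$. In rank one, separable algebraic elements of the completion lie in the henselization. So $\mathbf M\subset(\mathbf EK)^h$, and the disc lifts to the curve with function field $\mathbf MK$.

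Take a rational affinoid neighbourhood of our point inside the disc. The elements of $\mathbf MK$ without poles there are dense in its affinoid algebra. A sufficiently close approximation $x\in\mathbf MK$ to the disc coordinate still identifies this neighbourhood with an affinoid domain of the line. Hence $\mathbf MK$ is separable over $\mathbf M(x)$ and lies in its completion. So $\mathbf MK\subset\mathbf M(x)^h$.

Henselization commutes with directed unions. These inclusions therefore descend to a sufficiently large finite subextension $E'$ of $\mathbf E/E$. ∎

We now show by induction on $\delta\le2$ that $K$ has a chart. For $\delta=0$, apply the theorem of Knaf and Kuhlmann to $r$ elements of independent positive values, together with lifts of a transcendence basis of $Kv/k$.

Let $\delta\ge1$. Let $E\subset K$ be generated by such elements and $\delta-1$ further algebraically independent ones. Take $E',M,x$ from Lemma 5.4.

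1. The field $M$ has transcendence defect $\delta-1$, so it has a regular chart $R$.
2. Scale $x$ so that $v(x)>0$. Then $R[x]_{(\mathfrak m_R,x)}$ is a chart of $M(x)$.
3. By Lemma 5.3(1), $MK$ has a chart.
4. By Lemma 5.3(2), $E'K$ has a chart.
5. Choose a power $q$ of $p$ with $(E'K)^q\subset K$. Since $k$ is perfect, Frobenius carries this chart to a chart of $(E'K)^q$.
6. The extension $K/(E'K)^q$ is finite and purely inseparable. By Proposition 5.2, $K$ has a chart.

Proposition 5.1 now proves Theorem 1.1 in rank one.

### 5.4. Higher rank

The reduction to rank one is due to Novacoski and Spivakovsky [NS1]. We include it to keep track of $\delta$. The trivial valuation needs no argument.

Let $v_1$ be the rank one coarsening of $v$, and let $v_2$ be the induced valuation of $Kv_1$. Then $\delta(v)=\delta(v_1)+\delta(v_2)$. By Abhyankar's inequality, $\delta$ does not increase on passing to a subfield. So, by induction on the rank, we can uniformize $v_1$, and also $v_2$ on every finitely generated subfield of $Kv_1$.

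Take a regular local ring $R_1$ uniformizing $v_1$ and containing the given finite set. Write it as a localization of a finitely generated algebra whose generators include that set. A generator of negative $v$-value is a unit of $R_1$, and we replace it by its inverse. Thus $R_1=A_{\mathfrak p}$, where $A\subset\mathcal O_v$ is finitely generated and contains the given set.

Uniformize $v_2$ on the fraction field of $A/\mathfrak p$, and adjoin to $A$ lifts in $R_1$ of the new generators. We still have $A\subset\mathcal O_v$ and $A_{\mathfrak p}=R_1$. Now $A/\mathfrak p$ is regular at the centre of $v_2$.

Choose regular parameters $y_1,\dots,y_h\in\mathfrak p$ of $R_1$, and $b\in A\setminus\mathfrak p$ with $b\mathfrak p\subset(y)A$. Put
$$A'=A[y_1/b,\dots,y_h/b]\subset\mathcal O_v\cap R_1.$$
The centre $\mathfrak p'$ of $v_1$ on $A'$ has height $h$. It is generated by the $y_i/b$, and $A'/\mathfrak p'=A/\mathfrak p$. So at the centre of $v$, the ring $A'$ has a regular quotient by an ideal of height $h$ with $h$ generators. It is therefore regular there. This proves Theorem 1.1. ∎
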